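\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{\mathbb R}
\def\ga{\gamma}
\def\sA{\mathscr A}
\def\SS{\mathcal S}
\def\BB{\mathcal B}
\def\WW{\mathcal W}
\def\NN{\mathcal N}
\def\KK{\mathcal K}
\def\OO{\mathcal O}
\def\FF{\mathcal F}
\def\emin{\eta_{\min}}
\def\emax{\eta_{\max}}

\title{Extreme steady water waves with arbitrary adverse vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady gravity waves over a flat bed in a flow of constant adverse vorticity $\ga$. For every $\ga$ and every depth $d$ we construct an extreme solitary wave, with a stagnation point and a corner of $120^\circ$ at its crest. We also construct extreme periodic waves of every sufficiently long period. Their amplitude is comparable to $d+\ga^2d^2/g$. The main tool is an amplitude bound that is independent of the period and requires neither small vorticity nor any control of the slope.
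\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Consider a two-dimensional gravity wave of permanent form, viewed in the frame that moves with it. The fluid occupies a region $\Omega$ between the bed $\BB=\{Y=0\}$ and a free surface $\SS$, which is a simple curve but need not be a graph. If the vorticity is a constant $\ga$, the velocity is $(\Psi_Y,-\Psi_X)$, where
\begin{equation}\label{stream}
\begin{aligned}
\Delta\Psi&=-\ga&&\text{in }\Omega,\\
\Psi&=0&&\text{on }\SS,\\
\Psi&=-m&&\text{on }\BB,\\
|\nabla\Psi|^2+2gY&=Q&&\text{on }\SS.
\end{aligned}
\end{equation}
Here $g>0$ is gravity, $m$ is the mass flux and $Q$ is the Bernoulli constant. The speed along the surface is $q=\sqrt{Q-2gY}$. We orient the flow so that the outward normal derivative of $\Psi$ on $\SS$ is $-q$. With this convention the vorticity is \emph{adverse} if $\ga>0$ and \emph{favorable} if $\ga<0$.

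A periodic or solitary wave is called \emph{monotone} if it is symmetric about its crest line and the height decreases strictly along $\SS$ from the crest to the trough, or to infinity. Its \emph{depth} $d$ is the conformal depth in the periodic case (see Section~\ref{sect:ref}) and the depth at infinity in the solitary case. We write $q_c$ for the speed at the crest and $q_t$ for the speed at the trough, or at infinity. The amplitude is then $\sA=(q_t^2-q_c^2)/2g$. The wave is \emph{extreme} if $q_c=0$, so that the crest reaches the greatest height $Q/2g$ that Bernoulli's law allows.

The usual way to find an extreme wave is to follow a bifurcation curve, using amplitude bounds to pass to the limit. For strong adverse vorticity this route appears to be closed, because the waves on the curve overturn instead of forming a corner. Our main result is that extreme waves exist nevertheless.

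\begin{theorem}\label{thm:extreme}
Let $g>0$, $d>0$ and $\ga\ge0$ be arbitrary. There is an extreme monotone solitary wave of depth $d$ and vorticity $\ga$. There is also a number $L_0=L_0(g,d,\ga)$ such that, for every $L\ge L_0$, there is an extreme monotone wave of period $L$, depth $d$ and vorticity $\ga$.

The surface of each of these waves does not touch itself. It is smooth except at the crests, where it has a corner of $120^\circ$. With an absolute constant $C$,
\begin{equation}\label{height}
\frac14\Big(d+\frac{\ga^2d^2}{g}\Big)\le\sA\le C\Big(d+\frac{\ga^2d^2}{g}\Big).
\end{equation}
\end{theorem}

In particular, an extreme wave can be arbitrarily tall compared with the depth. The construction also gives smooth waves for every crest speed below
\[
q_*=\tfrac12\ga d+\sqrt{\tfrac14\ga^2d^2+gd},
\]
which is the surface speed of the critical shear flow of depth $d$.

\begin{theorem}\label{thm:speed}
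Let $g>0$, $d>0$, $\ga\ge0$ and $0<\kappa<q_*$. There is a smooth monotone solitary wave of depth $d$ and vorticity $\ga$ with $q_c=\kappa$. There are also such periodic waves of every sufficiently long period.
\end{theorem}

Both theorems rest on the following estimate.

\begin{theorem}\label{thm:bound}
There is an absolute constant $C$ such that every smooth monotone periodic wave with $\ga\ge0$ and $q_c>0$ satisfies
\[
q_t\le\max\big\{2q_c,\ C(\sqrt{gd}+\ga d)\big\},\qquad
\sA\le\max\Big\{\frac{3q_c^2}{2g},\ C^2\Big(d+\frac{\ga^2d^2}{g}\Big)\Big\}.
\]
\end{theorem}

The period and the size of $\ga$ are unrestricted, and the wave may overhang and contain critical layers. The waves that approximate those of Theorem~\ref{thm:extreme} show that the order $d+\ga^2d^2/g$ cannot be improved.

Two questions remain open. We do not treat periods $L<L_0$, because for these we cannot prevent neighboring crests from touching during the construction. We also do not decide whether the extreme waves overhang.

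\subsection{History}
For irrotational flow, extreme periodic waves were constructed by Toland \cite{T} and extreme solitary waves by Amick and Toland \cite{AT1}. The angle predicted by Stokes was established in \cite{AFT,P}. With vorticity, Varvaruca \cite{V} began the study of extreme waves, and Varvaruca and Weiss \cite{VW} classified the possible shapes of a stagnation point. The closest existence theorem is that of Kozlov and Lokharu \cite{KL}. It gives highest waves for favorable vorticity, and a list of alternatives for general vorticity. It concerns unidirectional flows. Lokharu and Wheeler \cite{LW} showed that in such flows, when the adverse vorticity exceeds a threshold, stagnation first occurs on the bed and not at the crest.

Global curves that allow critical layers and overhanging profiles were constructed by Constantin, Strauss and Varvaruca \cite{CSV1} for periodic waves and by Haziot and Wheeler \cite{HaW} for solitary waves. Computations \cite{SS,TP,VB1} indicate that for strong adverse vorticity these curves overturn and do not approach an extreme wave. Overhanging and self-touching waves have since been constructed for weak gravity \cite{HuW,G,DPMW}. Cadiot and Haziot \cite{CH} proved, with computer assistance, that for one choice of parameters the periodic curve ends in self-contact.

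Vanden-Broeck \cite{VB2} computed further families of solitary waves that do not bifurcate from a shear flow. Dyachenko and Hur \cite{DH1,DH2} found numerically that physical periodic waves reappear after a range of self-intersecting ones, and their results suggest that there is an extreme wave for every vorticity. Theorem~\ref{thm:extreme} proves the existence of such a wave in the solitary and long periodic settings. We know of no earlier construction for strong adverse vorticity.

Amplitude bounds for favorable vorticity were obtained in \cite{CSV2,LWW}, and for unidirectional flows with strong adverse vorticity in \cite{LW}. Our starting point is the work of Haziot and Strauss \cite{HS}. They bound the amplitude along the curve of \cite{CSV1} when $\ga>0$ is small and the slope or the convexity is controlled.

\subsection{Outline}
In Section~\ref{sect:ref} we pass to conformal variables and collect the properties of monotone waves. In Section~\ref{sect:bound} we prove Theorem~\ref{thm:bound}. A tall wave is heavy and so needs a wide base. If that base stood on a much thinner layer, the conformal factor would have to decay like $e^{-\pi x}$ between the two. A holomorphic function, modeled on the Hopf differential of a surface of constant mean curvature, shows that it cannot decay faster than $e^{-\pi x/2}$.

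In Section~\ref{sect:long} we derive regularity estimates that are uniform up to stagnation, and we show that long waves are nearly flat away from the crest. In Section~\ref{sect:extreme} we construct the waves. We first lower the crest speed of an irrotational wave and only then turn on the vorticity. This path avoids the curve that overturns. The solitary waves are obtained as limits of periodic ones, as in \cite{AT2}.

\section{Reformulation}\label{sect:ref}

From now on we use units in which $g=d=1$, and we assume $\ga\ge0$. The period is $2\Lambda$. In Sections~\ref{sect:ref} and~\ref{sect:bound} the constants $c,C>0$, and those implied by $\lesssim$ and $\asymp$, are absolute.

\subsection{Conformal variables and the surface equation}
That the conformal depth is $1$ means that $\Omega$ is the image of the strip $\{w=x+iy:-1<y<0\}$ under a conformal map $z=\xi+i\eta$ with $z(w+2\Lambda)=z(w)+2\Lambda$ and $\eta=0$ on $y=-1$. We place the crest at $z(0)$ and take $z(-i)=0$. Write
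\[
f=z'=e^{\tau+i\theta},\qquad\theta=0\ \text{ on }y=-1 .
\]
The traces of $\xi$ and $\eta$ on $y=0$ are $\xi_0$ and $\eta_0$. We keep the letters $\tau,\theta$ for their own traces, and regard $q=\sqrt{Q-2\eta_0}$ as a function of $x$. The function $\eta_0$ is even and has mean $1$. Its extreme values are $\emax=\eta_0(0)$ and $\emin=\eta_0(\Lambda)$.

For a smooth monotone periodic wave, $f$ is smooth and nonzero on the closed strip, $q>0$, $\eta_0>0$, and
\begin{equation}\label{mono}
\eta_0'<0\quad\text{and}\quad0<\xi_0<\Lambda\qquad\text{on }(0,\Lambda).
\end{equation}
Conversely, these conditions make the surface a simple curve above the bed, and hence make $z$ injective.

We use the three kernels
\[
k(s)=\frac{\pi}{4\sinh^2(\pi s/2)},\qquad
k_0(s)=\frac{\pi}{4\cosh^2(\pi s/2)},\qquad
k_1(s)=\frac1{2\cosh(\pi s/2)}.
\]
The last two have integral $1$. Let $h$ be periodic and harmonic in the strip, with trace $h_0$ on $y=0$. If $h_y=0$ on $y=-1$, then $h(\cdot,-1)=k_1*h_0$. If instead $h=0$ on $y=-1$, then
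\[
h_y(\cdot,-1)=k_0*h_0,\qquad
h_y(x,0)=h_0(x)+\mathrm{p.v.}\!\int_\R k(s)\big(h_0(x)-h_0(x-s)\big)\,ds .
\]

Let $\psi=\Psi\circ z$. The function $\psi+\frac\ga2\eta^2$ is harmonic, with boundary values $\frac\ga2\eta_0^2$ and $-m$. Computing $\psi_y(x,0)$ from the last formula, we find that the Bernoulli condition is equivalent to
\begin{equation}\label{T}
T:=qe^{\tau}=-m+\frac\ga2\big(\eta_0^2+J\big),\qquad
J(x):=\int_\R k(s)\big(\eta_0(x)-\eta_0(x-s)\big)^2ds .
\end{equation}
This is the surface equation of \cite{CSV1}. The commutator is written as a positive integral, as in \cite{BDT,CSV2,HS}. Its smoothing effect is standard.

\begin{lemma}\label{lem:gain}
Let $\eta_0$ be bounded on $\R$, and let $I'$ be an interval compactly contained in an interval $I$. If $\eta_0\in C^\alpha(I)$ with $\frac12<\alpha<1$, then $J\in C^{2\alpha-1}(I')$. If $\eta_0\in C^{j,\alpha}(I)$ with $j\ge1$ and $0<\alpha<1$, then $J\in C^{j,\alpha'}(I')$ for all $\alpha'<\alpha$. In both cases the norm of $J$ is controlled by those of $\eta_0$.
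\end{lemma}

\begin{proof}
Only small $s$ matter, and $k(s)\le s^{-2}$. In the first case, a shift of $x$ by $r$ changes the integrand by $O(|s|^{\alpha-2}\min(|s|,r)^\alpha)$, whose integral is $O(r^{2\alpha-1})$. In the second case we differentiate $j$ times. In each resulting product of two differences, one factor is a difference of a $C^{1,\alpha}$ function and the other of a $C^\alpha$ function. The shift changes the integrand by $O(|s|^{-1}\min(|s|,r)^\alpha)$, whose integral is $O(r^\alpha\log\frac1r)$.
\end{proof}

The vertical velocity $v=-\Psi_X\circ z$ is harmonic. Therefore
\begin{equation}\label{H}
H:=2(\Psi_{zz}\circ z)f^2=\frac\ga2f^2-(v_x-iv_y)f
\end{equation}
is holomorphic. On the surface we have $2\Psi_z=iqe^{-i\theta}$. Differentiating this in $x$ and using $\Psi_{z\bar z}=-\ga/4$ gives
\begin{equation}\label{Htop}
H=\frac\ga2e^{2\tau}+(q\theta'+iq')e^\tau,\qquad q'=-\frac{e^\tau\sin\theta}{q},\qquad\text{on }y=0 .
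\end{equation}
A comparison of \eqref{H} and \eqref{Htop} yields
\begin{equation}\label{robin}
v=-q\sin\theta,\qquad v_y=Wv,\qquad
W:=\theta'+e^\tau\Big(\frac\ga q+\frac{\cos\theta}{q^2}\Big),\qquad\text{on }y=0 .
\end{equation}
On the bed we put $\varphi(x):=f(x,-1)=k_0*\eta_0(x)$. Since $v=0$ there,
\begin{equation}\label{Hbed}
H=\frac\ga2\varphi^2+i\varphi v_y\qquad\text{on }y=-1 .
\end{equation}

\subsection{Properties of monotone waves}
In this subsection and in Section~\ref{sect:bound} we fix a smooth monotone periodic wave. Let $D=(0,\Lambda)\times(-1,0)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] In $D$ we have $-\pi<\theta<0$, $0<v\le q_t$ and $\operatorname{Im}H\ge\eta_x^2/q_t$.
\item[(b)] The function $\varphi$ decreases on $[0,\Lambda]$, has mean $1$, and satisfies $|\varphi'|\le\pi\varphi$. Moreover $\eta_0\lesssim\varphi$ on $[1,\Lambda]$, $|f|\lesssim\varphi$ for $y\le-\frac12$, and $\eta\asymp\varphi$ for $-\frac34\le y\le-\frac12$.
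\item[(c)] We have $-q_t\le\Psi_Y\le q_t+\ga\emax$ and $-q_t\emin\le m\le q_t+\ga$.
\item[(d)] For every $x$ and both signs, $\displaystyle\int_x^{x+1}e^{\pm\tau/4}\lesssim\varphi(x)^{\pm1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The harmonic function $\eta_x=\operatorname{Im}f$ is negative on the top of $D$ and vanishes on the other three sides. So it is negative in $D$, which gives the range of $\theta$. The same argument applies to $v$, by \eqref{robin}. The function $\operatorname{Im}H-\eta_x^2/q_t$ is superharmonic and vanishes on the vertical sides. It is nonnegative on the top by \eqref{Htop} and on the bed by \eqref{Hbed}.

(b) We have $\varphi'=\eta_{xy}(\cdot,-1)\le0$ on $[0,\Lambda]$, and $|k_0'|\le\pi k_0$. The bound on $\eta_0(x)$ holds because $\eta_0\ge\eta_0(x)$ on $[x-1,x]$. The other two bounds follow by comparing the Poisson kernel of the strip, and its gradient, with $k_0$.

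(c) On the bed $\Psi_{YY}=-\ga\le0$. By the Hopf lemma, $\Psi_Y$ attains its minimum on $\SS$, and $\Psi_Y+\ga Y$ attains its maximum there. This gives the first pair of bounds. Integration along the trough line gives $m\ge-q_t\emin$. Since $\psi$ is superharmonic, $\psi\ge my$, and so
\[
m\le\psi_y(\Lambda,-1)\le\varphi(\Lambda)\big(q_t+\ga\,k_1*\eta_0(\Lambda)\big).
\]
By the maximum principle $k_1*\eta_0$, like $\varphi$, decreases on $[0,\Lambda]$. Both have mean $1$, so both are at most $1$ at $\Lambda$.

(d) The functions $f^{\pm1/4}$ are real on the bed, so their real parts have zero normal derivative there. Hence $k_1*\big(e^{\pm\tau/4}\cos\frac\theta4\big)=\varphi^{\pm1/4}$. Now use $|\theta|<\pi$.
\end{proof}

The pressure is $P=\frac12Q-Y-\frac12|\nabla\Psi|^2-\ga\Psi$. The vertical Euler equation reads
\begin{equation}\label{euler}
\partial_X(-\Psi_X\Psi_Y)+\partial_Y(P+\Psi_X^2)=-1,
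\end{equation}
and the vector field on the left has no flux through $\SS$. It follows that the wave cannot be too narrow at any level.

\begin{lemma}\label{lem:breadth}
For $0<x\le\Lambda$, put $b=\xi_0(x)$ and $t=\emax-\eta_0(x)$. Then
\begin{equation}\label{breadth}
\tfrac4{15}\,q(x)\,t^2\le\ga q_t^2\,t\,b+\tfrac12q_t\,b^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_1=\eta_0(x)$. Let $U$ be the part of the fluid with $0<X<\Lambda$ and $Y>Y_1$. Its base is the segment $0<X<b$, on which $0\le\Psi\le q_t(b-X)$ by Lemma~\ref{lem:basic}(a). Integration of \eqref{euler} over $U$ gives
\[
|U|=\int_0^b(P+\Psi_X^2)\,dX\le\int_0^b\tfrac12\big(q(x)^2+\Psi_X^2\big)\,dX\le q_t^2b .
\]
Green's identity for $\Psi$ and $Y-Y_1$ gives
\[
\int_{\SS\cap\partial U}q\,(Y-Y_1)\,ds=\ga\iint_U(Y-Y_1)+\int_0^b\Psi(X,Y_1)\,dX\le\ga t|U|+\tfrac12q_tb^2 .
\]
Since $2t\le q(x)^2$, the speed at height $Y_1+r$ is at least $q(x)\sqrt{1-r/t}$. So the left side is at least $q(x)\int_0^tr\sqrt{1-r/t}\,dr=\frac4{15}q(x)t^2$.
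\end{proof}

\section{The amplitude bound}\label{sect:bound}

The length scale on which vorticity or gravity competes with inertia is
\[
R:=\Big(\frac\ga{q_t}+\frac1{q_t^2}\Big)^{-1}.
\]
We must show that $R\lesssim1$ whenever $q_t\ge2q_c$.

\subsection{The size of the base}

\begin{lemma}\label{lem:base}
If $q_t\ge2q_c$, then $\varphi(0)\gtrsim R$.
\end{lemma}

\begin{proof}
Let $z(x)$, with $0\le x\le\Lambda$, be a point of $\SS$ nearest to the origin, and let $\rho=|z(x)|$. By reflection in the bed, $z$ extends to a univalent map of $-2<y<0$ whose image contains the disk $|z|<\rho$. The Schwarz lemma for the inverse map gives $\rho\le\frac4\pi\varphi(0)$.

By hypothesis $\sA\ge\frac38q_t^2$. If $\rho\ge\sA/10$, then $\rho\gtrsim q_t^2\ge R$. Otherwise we apply \eqref{breadth}, in which now
\[
t\ge\sA-\rho\ge\tfrac9{10}\sA,\qquad b\le\rho\le\tfrac19t,\qquad q(x)\ge\sqrt{2t}\ge\tfrac45q_t .
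\]
The result is $\frac15q_tt^2\le\ga q_t^2t\rho$. Thus $\ga\rho\gtrsim q_t$, and again $\rho\gtrsim R$.
\end{proof}

\subsection{Two rates of decay}
The first lemma says that $\varphi$ decays at the rate $\pi$ as long as $1\ll\varphi\ll R$.

\begin{lemma}\label{lem:fast}
There is an absolute constant $c_0\in(0,1)$ such that, if $R\ge1$, $2\le x_1\le x\le\Lambda-2$ and $\varphi(x_1)\le c_0R$, then
\[
\varphi(x)\lesssim e^{-\pi(x-x_1)}\varphi(x_1)+\frac{\varphi(x_1)^2}{R}+1 .
\]
\end{lemma}

\begin{proof}
Since $R\ge1$ we have $\ga\le q_t$, and so $|m|\le2q_t$ by Lemma~\ref{lem:basic}(c). Let $E=k_0*\eta_0^2$. Then $\varphi^2\le E$ and $|E'|\le\pi E$. We claim that at every $x\in[2,\Lambda-2]$ with $\varphi(x)\le c_0R$,
\begin{equation}\label{phiE}
q_t\varphi(x)\lesssim q_t+\ga E(x),\qquad \ga E(x)\lesssim q_t\big(\varphi(x)+1\big).
\end{equation}

On $[x-1,x+2]$ we have $\eta_0\lesssim\varphi(x)\le c_0q_t^2$. Hence $q\ge\frac12q_t$ there if $c_0$ is small. Split $J=J_1+J_2$ into the contributions of $|s|<1$ and $|s|\ge1$. For $|s|\ge1$ we have $k\asymp k_0$, and therefore
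\[
J_2+\varphi(x)^2\asymp E(x)\qquad\text{on }[x,x+1].
\]
On the same interval, $J_1$ is at most a constant times the square of the Hardy--Littlewood maximal function of $\eta_0'\mathbf 1_{[x-1,x+2]}$. By monotonicity the latter function has $L^1$ norm $\lesssim\varphi(x)$. The weak $(1,1)$ inequality gives $J_1\lesssim\varphi(x)^2$ outside a set of measure $\frac14$. Lemma~\ref{lem:basic}(d) and Chebyshev's inequality give $e^\tau\asymp\varphi(x)$ outside another set of measure $\frac14$.

At a point of $[x,x+1]$ outside both sets, $T\asymp q_t\varphi(x)$ and $\eta_0^2+J+\varphi(x)^2\asymp E(x)$. Now \eqref{phiE} follows from \eqref{T}, since $\ga\varphi(x)\le\ga R\le q_t$.

Next we estimate $E(x)=\int k_0(x-s)\eta_0(s)^2\,ds$. For $x_1\le s\le2\Lambda-x_1$ we have $\eta_0(s)\le\eta_0(x_1)\lesssim\varphi(x_1)$. For $s<x_1$ we have $k_0(x-s)\lesssim e^{-\pi(x-x_1)}k_0(x_1-s)$. By symmetry about $\Lambda$, the range $s>2\Lambda-x_1$ contributes no more than the range $s<x_1$. Thus
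\[
E(x)\lesssim e^{-\pi(x-x_1)}E(x_1)+\varphi(x_1)^2 .
\]
We combine this with the first inequality of \eqref{phiE} at $x$ and the second at $x_1$, and use $\ga/q_t\le1/R$.
\end{proof}

The second lemma says that once $\varphi$ has begun to fall, it cannot fall faster than at the rate $\pi/2$.

\begin{lemma}\label{lem:slow}
There is an absolute constant $\delta_0>0$ with the following property. Let $\ell\ge1$, $x_1\ge1$ and $x_1+\ell\le x\le\Lambda-1$. If $\varphi(x_1)\le R$ and $\varphi(x_1+\ell)\le\delta_0\varphi(x_1)$, then
\[
\varphi(x)\gtrsim\frac1{\ell^2}\,e^{-\pi(x-x_1)/2}\,\frac{\varphi(x_1)^2}{R}.
\]
\end{lemma}

\begin{proof}
Let $G=\operatorname{Im}H$, which is nonnegative in $D$, and put
\[
\mu(x)=\int_{-1}^0G(x,y)\cos\frac{\pi(y+1)}2\,dy .
\]
We first bound $\mu$ from above. For $y\le-\frac12$ we have $|\nabla v|\lesssim q_t$, because $v$ is harmonic, bounded by $q_t$ and zero on the bed. So \eqref{H} gives $|H|\lesssim q_t\varphi+\ga\varphi^2$ there. For $-\frac12<y<0$, Harnack's inequality gives $G(x,y)\le G(x,-\frac12)/|y|$. Since $\ga\varphi(x)\le q_t$,
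\begin{equation}\label{muup}
\mu(x)\lesssim q_t\varphi(x).
\end{equation}

By \eqref{Hbed} and the Cauchy--Riemann equations, $G_y=\ga\varphi\varphi'$ on the bed. Two integrations by parts give
\begin{equation}\label{muode}
-\mu''+\frac{\pi^2}4\mu=\ga\varphi|\varphi'|+\frac\pi2G(\cdot,0)\ge0,\qquad\mu(0)=\mu(\Lambda)=0 .
\end{equation}
For $1\le s\le x\le\Lambda-1$, the Green function of this problem is at least $ce^{-\pi(x-s)/2}$. Taking $\delta_0\le\frac12$, we get
\[
\mu(x)\gtrsim e^{-\pi(x-x_1)/2}\int_{x_1}^{x_1+\ell}\ga\varphi|\varphi'|\gtrsim e^{-\pi(x-x_1)/2}\,\ga\,\varphi(x_1)^2 .
\]

Comparison with $\sinh\frac\pi2(\Lambda-x)$ in \eqref{muode} also gives $\mu(x)\gtrsim e^{-\pi(x-s)/2}\mu(s)$. If $\delta_0$ is small, Lemma~\ref{lem:basic}(b) shows that $\eta(x_1,y)-\eta(x_1+\ell,y)\gtrsim\varphi(x_1)$ for $-\frac34\le y\le-\frac12$. Since $G\ge\eta_x^2/q_t$, the Cauchy--Schwarz inequality gives $\int_{x_1}^{x_1+\ell}\mu\gtrsim\varphi(x_1)^2/(\ell q_t)$. Averaging over $s\in[x_1,x_1+\ell]$, we get
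\[
\mu(x)\gtrsim e^{-\pi(x-x_1)/2}\,\frac{\varphi(x_1)^2}{\ell^2q_t}.
\]
Add the two lower bounds, recall that $\ga+1/q_t=q_t/R$, and compare with \eqref{muup}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bound}}
Assume $q_t\ge2q_c$ and $R\ge1$. By Lemma~\ref{lem:fast} we can fix first a large $\ell$, with $e^{-3\pi\ell/4}\le\delta_0$, and then a small $\delta\le c_0$, such that
\begin{equation}\label{step}
\varphi(x+\ell)\le e^{-3\pi\ell/4}\varphi(x)\quad\text{whenever}\quad 2\le x\le\Lambda-\ell-2,\quad\delta^{-1}\le\varphi(x)\le\delta R .
\end{equation}
By Lemma~\ref{lem:base} and $|\varphi'|\le\pi\varphi$, we may also assume that $\varphi\ge\delta R$ on $[0,2]$. Let $n$ be a positive integer and suppose that
\begin{equation}\label{Rbig}
\delta R\,e^{-\pi(n\ell+2)}>\delta^{-1}.
\end{equation}
Since $\varphi(\Lambda)\le1$, there is $x_1\in[2,\Lambda)$ with $\varphi(x_1)=\delta R$. By \eqref{Rbig} and $|\varphi'|\le\pi\varphi$, we have $\varphi>\delta^{-1}$ on $[x_1,x_1+n\ell+2]$. In particular this interval lies to the left of $\Lambda$. We apply \eqref{step} $n$ times and then Lemma~\ref{lem:slow}, and obtain
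\[
\frac{c}{\ell^2}\,e^{-\pi n\ell/2}\,\delta^2R\le\varphi(x_1+n\ell)\le e^{-3\pi n\ell/4}\,\delta R .
\]
This is false for a sufficiently large absolute $n$, and for that $n$ the inequality \eqref{Rbig} must fail. Thus $R\lesssim1$, which means that $q_t\lesssim1+\ga$. The bound on $\sA$ follows. \qed

\section{Regularity and long waves}\label{sect:long}

Fix $\ga_0\ge0$ and $q_0>0$. Let $\WW$ be the class of smooth monotone periodic waves with
\[
\Lambda\ge1,\qquad0\le\ga\le\ga_0,\qquad0<q_c\le q_0,\qquad m\le-\tfrac12 .
\]
Constants in this section may depend on $\ga_0$ and $q_0$, but not on the wave or its period.

\subsection{Uniform regularity}

\begin{proposition}\label{prop:reg}
The waves in $\WW$ have the following properties.
\begin{enumerate}
\item[(a)] The numbers $Q$, $|m|$ and $1/\emin$ are bounded, $\Psi>0$ in $\Omega$, and $|\nabla\Psi|^2\le C(\frac12Q-Y)$.
\item[(b)] We have $\frac12\le T\le C$, and $|z(w)-z(w')|\le C|w-w'|^{2/3}$ for $|w-w'|\le1$.
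\item[(c)] For every $\delta>0$ and every $j$, the functions $\tau$ and $\theta$ are bounded in $C^j([\delta,2\Lambda-\delta])$. For waves with $q_c\ge\kappa>0$ they are bounded in $C^j(\R)$, by a constant that depends also on $\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Theorem~\ref{thm:bound} bounds $q_t$, and hence $\emax\le1+\sA$ and $Q$. Lemma~\ref{lem:basic} then bounds $|m|$, $1/\emin$ and $|\nabla\Psi|$. It follows that $\Psi$ and $P$ are bounded. Since $m<0$, the superharmonic function $\Psi$ is positive.

As in \cite{W}, the function $P+\frac\ga2\Psi$ is superharmonic, because its Laplacian is $\frac12\ga^2-|\nabla^2\Psi|^2$. It vanishes on $\SS$ and is bounded on $\BB$, where $\frac12Q-Y\ge1$. So it is at least $-C(\frac12Q-Y)$, and the gradient bound follows.

(b) The lower bound on $T$ is immediate from \eqref{T}. For the upper bound we first show that $T$ cannot concentrate. Fix $x_0\in\R$. For $r\le\frac12$, let $a(r)$ be the area of the image of the half-disk $\{|w-x_0|<r,\ y<0\}$, and let $l(r)$ be the length of the image of its semicircle. We integrate \eqref{euler} and $\Delta\Psi=-\ga$ over this image, and we apply the Cauchy--Schwarz inequality on the semicircle. This gives
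\[
a(r)\le Cl(r),\qquad\int_{x_0-r}^{x_0+r}T\,dx\le\ga a(r)+Cl(r)\le Cl(r),\qquad l(r)^2\le\pi r\,a'(r).
\]
The first and third inequalities imply $(-1/a)'\ge c/r$, so that $a(\frac14)\le C$. The third then shows that for $r<\frac18$ there is $s\in(r,\frac14)$ with $l(s)^2\le C/\log\frac1r$. Hence
\begin{equation}\label{omega}
\omega(r):=\sup_{x_0}\int_{x_0-r}^{x_0+r}T\,dx\le C\big(\log\tfrac1r\big)^{-1/2}.
\end{equation}

Let $p=q^3$. Then $|p'|=3q|\eta_0'|\le3T$ and $\eta_0=\frac12(Q-p^{2/3})$. Let $MT$ be the maximal function of $T$ over intervals of length at most $1$. For $|s|\le r$ we get
\[
|\eta_0(x)-\eta_0(x-s)|\le C\min\{\omega(r),\,|s|\,MT(x)\}^{2/3}.
\]
Inserting this in \eqref{T}, and bounding the part $|s|>r$ trivially, we obtain
\[
T\le C/r+C\,\omega(r)^{1/3}\,MT .
\]
The quantity $N=\sup_x\|T\|_{L^8(x,x+1)}$ is finite, because the wave is smooth and periodic. The maximal theorem gives $N\le C/r+C\omega(r)^{1/3}N$. By \eqref{omega} we can fix $r$ so that the last term is absorbed, and then $N\le C$.

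It follows that $p$ is bounded in $C^{7/8}$ and $\eta_0$ in $C^{7/12}$. By Lemma~\ref{lem:gain}, $T\le C$. Therefore $p$ is Lipschitz and $\eta_0$ is bounded in $C^{2/3}$. This gives $|f|=|\nabla\eta|\le C|y|^{-1/3}$, and so the H\"older bound for $z$.

(c) For $0<x\le1$, the monotonicity of $q$ and Lemma~\ref{lem:basic}(d) give
\[
cx\le\int_0^xT^{1/4}\le q(x)^{1/4}\int_0^1e^{\tau/4}\le Cq(x)^{1/4}.
\]
So $q$ is bounded below on the sets in question. There $\tau=\log(T/q)$ is bounded in $C^{1/3}$, by (b) and Lemma~\ref{lem:gain}. Since $|\theta|<\pi$ in the whole strip, the local Schauder estimates for conjugate functions give the same bound for $\theta$, and hence for $\eta_0'=e^\tau\sin\theta$. Each further use of Lemma~\ref{lem:gain} gains a derivative.
\end{proof}

\subsection{Long waves}
In our units $q_*(\ga)$ is the positive root of $q^2=\ga q+1$.

\begin{proposition}\label{prop:long}
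For every $\varepsilon>0$ there is $X_\varepsilon$ such that each wave in $\WW$ with $\Lambda\ge X_\varepsilon$ satisfies
\[
|\eta_0-1|+|\theta|\le\varepsilon\ \text{ on }[X_\varepsilon,\Lambda],\qquad q_t\ge q_*(\ga)-\varepsilon,\qquad m\le-1+\varepsilon .
\]
\end{proposition}

\begin{proof}
Take any sequence of waves in $\WW$ with $\Lambda_n\to\infty$. After passing to a subsequence, their values of $\ga$, $m$, $Q$ and $\emin$ converge to limits $\ga$, $m$, $Q$ and $h_0>0$. Define
\[
\bar q(h)=-\frac mh+\frac{\ga h}2,\qquad B(h)=\bar q(h)^2+2h .
\]
These are the surface speed and the Bernoulli constant of the shear flow of depth $h$ and flux $m$. The function $B$ is strictly convex.

We first compare each wave with the shear flow of the same flux and vorticity and of depth $\emin$, as in \cite{KN}. The difference of the stream functions is harmonic in $0<Y<\emin$. It vanishes on the bed, is nonnegative on $Y=\emin$, and vanishes at the trough. So $q_t$ is at least the surface speed of that shear flow. In the limit,
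\begin{equation}\label{Bh}
B(h_0)\le Q .
\end{equation}

Now let $x_n\le\Lambda_n$ be any points with $x_n\to\infty$. The profiles are monotone and uniformly bounded. Hence $[\frac12x_n,x_n]$ contains intervals whose lengths tend to infinity and on which the oscillation of $\eta_0$ tends to zero. We translate their centers to the origin and use Proposition~\ref{prop:reg}(c). Along a subsequence, $\eta_0\to h$ and $f\to h$ smoothly on bounded sets, where $h\ge h_0$ is a constant. By \eqref{T}, $q\to\bar q(h)$, and so $B(h)=Q$.

Since $v>0$ in $D$, the boundary condition \eqref{robin} implies
\[
\iint_D|\nabla\chi|^2-\int_0^\Lambda W\chi(x,0)^2\,dx=\iint_Dv^2\,\big|\nabla(\chi/v)\big|^2\ge0
\]
for $\chi=(y+1)\zeta(x)$ with $\zeta\in C_c^\infty(0,\Lambda)$. We pass to the limit with $\zeta$ fixed in the translated variable, and then dilate $\zeta$. This gives
\begin{equation}\label{super}
h\Big(\frac{\ga}{\bar q(h)}+\frac1{\bar q(h)^2}\Big)\le1 ,
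\end{equation}
which is equivalent to $B'(h)\le0$. So $B$ is strictly decreasing on $(0,h]$, and \eqref{Bh} forces $h=h_0$. By monotonicity, $\eta_0(x_n)\to h_0$.

This holds for every choice of $x_n$. With $x_n=\sqrt{\Lambda_n}$ it shows that the mean of $\eta_0$ tends to $h_0$, so $h_0=1$. Applied to $\frac12x_n$, it shows that $\eta_0\to1$ uniformly on $[\frac12x_n,2\Lambda_n-\frac12x_n]$. Then $\theta(x_n)\to0$ by Proposition~\ref{prop:reg}(c). Finally $q_t\to\bar q(1)$, and \eqref{super} says that $\bar q(1)\ge q_*(\ga)$. Consequently $-m=\bar q(1)-\frac12\ga\ge1$. A sequence of counterexamples to the proposition would contradict one of these conclusions.
\end{proof}

Take $\varepsilon=\frac14$ and $X_*=X_{1/4}$. By Proposition~\ref{prop:reg}(b), $\xi_0$ is bounded on $[0,X_*]$. So there is $\Lambda_1$ such that every wave in $\WW$ with $\Lambda\ge\Lambda_1$ satisfies
\begin{equation}\label{margin}
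m\le-\tfrac34,\qquad q_t\ge q_*(\ga)-\tfrac14,\qquad\xi_0\le\Lambda-1\ \text{ on }[0,X_*],\qquad|\theta|\le\tfrac14\ \text{ on }[X_*,\Lambda].
\end{equation}
The last two inequalities pass to limits, and they imply that $\xi_0<\Lambda$ on $[0,\Lambda)$. In this way they keep neighboring crests apart.

\section{Extreme waves}\label{sect:extreme}

\subsection{Continuation in the crest speed and the vorticity}
Write $\sigma=\pi/\Lambda$. The path that we follow begins with irrotational waves, for which we need the following bound.

\begin{lemma}\label{lem:irrot}
There is an absolute constant $C_1$ such that $q_c\le C_1$ for every smooth monotone periodic wave with $\ga=0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:bound} we may assume $q_t\le2q_c$. Now $T$ is constant. Since $k_1*\tau(\Lambda)=\log\varphi(\Lambda)\le0$, the minimum $T/q_t$ of $e^\tau$ is at most $1$. So on the top of $D$,
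\[
-\theta_y=-\tau_x=\frac{T|\sin\theta|}{q^3}\le\frac2{q_c^2}\,|\theta| .
\]
Green's identity with $\sin\sigma x\,\sinh\sigma(y+1)$ gives $1\le\sigma\coth\sigma\le2/q_c^2$.
\end{proof}

Fix $\ga_0\ge0$ and $\kappa_0\in[\frac12,q_*(\ga_0))$. Let $\WW$ be the class of Section~\ref{sect:long} with $q_0=\max\{\kappa_0,C_1\}$.

\begin{proposition}\label{prop:exist}
There is $\Lambda_0\ge\Lambda_1$ such that, for every $\Lambda\ge\Lambda_0$ and every $\kappa\in(0,\kappa_0]$, the class $\WW$ contains a wave with period $2\Lambda$, vorticity $\ga_0$ and $q_c=\kappa$.
\end{proposition}

\begin{proof}
\emph{Step 1: the path.}
Choose a continuous path $(\ga(\lambda),\kappa(\lambda))$, $0<\lambda<\infty$, as follows. For $\lambda\ge\frac12$ it equals $(0,\lambda)$. As $\lambda$ decreases from $\frac12$ to $0$, it moves along straight segments from $(0,\frac12)$ to $(\ga_0,\frac12)$, then to $(\ga_0,\kappa_0)$, and then toward $(\ga_0,0)$. Put
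\[
\nu(\lambda)=\frac{\ga(\lambda)}{\kappa(\lambda)}+\frac1{\kappa(\lambda)^2}.
\]
Since $\kappa_0<q_*(\ga_0)$, we have $\inf_{\lambda\le1/2}\nu>1$. We take $\Lambda_0\ge\Lambda_1$ so large that $\sigma\coth\sigma$ is below this infimum for $\Lambda\ge\Lambda_0$. Then the equation $\nu(\lambda)=\sigma\coth\sigma$ has exactly one root $\lambda_*$, and $\frac12<\lambda_*<1$.

\emph{Step 2: a fixed point problem.}
We write \eqref{T} as a compact perturbation of the identity, in the manner of Wahl\'en and Weber \cite{WW}. Let $\mathcal X$ be the space of odd $2\Lambda$-periodic functions of class $C^{1,1/2}$. Extend $\theta\in\mathcal X$ harmonically, with $\theta=0$ on $y=-1$. Choose $\tau$ so that $\tau+i\theta$ is holomorphic and $e^\tau$ has mean $1$ on $y=-1$. This determines $z$, $\eta_0$ and $J$. With $(\ga,\kappa)$ taken at $\lambda$, define
\[
q=\sqrt{\kappa^2+2(\max\eta_0-\eta_0)},\qquad T=-m+\frac\ga2(\eta_0^2+J),
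\]
where $m$ is chosen so that $T(0)=q(0)e^{\tau(0)}$.

Let $\OO\subset(0,\infty)\times\mathcal X$ be the open set on which $T>0$, and put
\[
\FF(\lambda,\theta)=\mathcal C\log(T/q),\qquad\mathcal C\cos n\sigma x=-\tanh(n\sigma)\sin n\sigma x\quad(n\ge0).
\]
The operator $\mathcal C$ takes the trace of $\tau$ to that of $\theta$, and its kernel consists of the constants. So $\theta=\FF(\lambda,\theta)$ if and only if $T=qe^\tau$, which is \eqref{T}. In particular, the set of fixed points is invariant under translation by $\Lambda$.

By Lemma~\ref{lem:gain}, $\FF$ is continuous and locally bounded with values in $C^{2,1/4}$. Hence it is locally compact on $\OO$. The same lemma shows that fixed points are smooth.

Near $\theta=0$ we have $\eta_0'=\theta+O(\|\theta\|^2)$ and $\log(T/q)=\text{const}+\nu\eta_0+O(\|\theta\|^2)$. Thus
\begin{equation}\label{lin}
\FF(\lambda,\theta)=\nu(\lambda)\mathcal L\theta+O(\|\theta\|^2),\qquad\mathcal L\sin n\sigma x=\frac{\tanh n\sigma}{n\sigma}\sin n\sigma x .
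\end{equation}
A simple eigenvalue of $\nu\mathcal L$ crosses $1$ at $\lambda_*$, so the Leray--Schauder index of $\theta=0$ changes there.

Consider the closure in $\OO$ of the set of fixed points with $\theta\ne0$. Let $\KK$ be its component containing $(\lambda_*,0)$. By Rabinowitz's theorem \cite{R} (see also \cite[\S II.3]{K}), either $\KK$ contains a point $(\lambda,0)$ with $\lambda\ne\lambda_*$, or $\KK$ is not a compact subset of $\OO$.

\emph{Step 3: the shape is preserved.}
Let $\NN$ be the set of fixed points for which
\[
\eta_0>0,\qquad\eqref{mono}\text{ holds},\qquad\theta'(0)<0<\theta'(\Lambda),\qquad m<-\tfrac12 .
\]
Let $\NN'$ be its translate by $\Lambda$. Each point of $\NN$ is a smooth monotone wave with $q_c=\kappa(\lambda)$. By Lemma~\ref{lem:irrot} it belongs to $\WW$, so it satisfies \eqref{margin}. The set $\NN$ is clearly open in the set of fixed points.

Now let $(\lambda,\theta)\in\OO$ be a limit of points of $\NN$, with $\theta\ne0$. We argue as in \cite{CSV1}. The function $v$ is nonnegative and not identically zero in $D$, so it is positive there. If it vanished at a point of the open top side, then \eqref{robin} would give $v_y=0$, contrary to the Hopf lemma. Hence $\eta_0'<0$ on $(0,\Lambda)$. If $\theta'$ vanished at $0$ or $\Lambda$, then by \eqref{robin} and symmetry $v$ would vanish to second order at that corner. This contradicts Serrin's corner lemma \cite{S}.

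The inequalities \eqref{breadth} and \eqref{margin} pass to the limit. The first gives $\xi_0>0$ on $(0,\Lambda)$. The second gives $\xi_0<\Lambda$ there, and $m\le-\frac34$. Finally $\eta_0>0$ by Proposition~\ref{prop:reg}(a). Thus $(\lambda,\theta)\in\NN$.

Suppose instead that points $(\lambda_n,\theta_n)$ of $\NN$ converge to $(\lambda,0)$. By \eqref{lin}, a subsequence of $\theta_n/\|\theta_n\|$ converges to an eigenfunction of $\nu(\lambda)\mathcal L$ with eigenvalue $1$. It has one sign on $(0,\Lambda)$, so $\lambda=\lambda_*$.

Conversely, consider any sequence of nontrivial fixed points that tends to $(\lambda_*,0)$. Along subsequences, $\theta_n/\|\theta_n\|$ converges in $\mathcal X$ to a nonzero multiple of $\sin\sigma x$, and $m\to-\lambda_*<-\frac12$. So all nontrivial fixed points near $(\lambda_*,0)$ lie in $\NN\cup\NN'$.

It follows that $\KK\cap\big(\NN\cup\NN'\cup\{(\lambda_*,0)\}\big)$ is open and closed in $\KK$. It is therefore all of $\KK$.

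\emph{Step 4: conclusion.}
By Step 3 the first alternative in Step 2 is impossible, so $\KK$ is not compact. On $\KK$ the parameter $\lambda$ is bounded above by Lemma~\ref{lem:irrot}, and $T\ge\frac12$. By Proposition~\ref{prop:reg}(c), the part of $\KK$ with $\lambda\ge\lambda_1$ is a compact subset of $\OO$ for every $\lambda_1>0$. Hence $\inf_\KK\lambda=0$. Since $\KK$ is connected, $\lambda$ takes every value in $(0,\lambda_*)$ on it. The path passes through $(\ga_0,\kappa)$ for every $\kappa\in(0,\kappa_0]$, and the proof is complete.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:extreme} and~\ref{thm:speed}}
Let $\ga\ge0$ and $0\le\kappa<q_*(\ga)$. Apply Proposition~\ref{prop:exist} with $\ga_0=\ga$ and $\kappa_0=\max\{\kappa,\frac12\}$. If $\kappa>0$, this already gives the periodic waves of Theorem~\ref{thm:speed}. In the remaining cases we take a sequence of these waves with $q_c\to\kappa$, and with either $\Lambda\ge\Lambda_0$ fixed or $\Lambda\to\infty$.

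\emph{The limit wave.}
By Proposition~\ref{prop:reg}, along a subsequence $m$ and $Q$ converge, and the maps $z$ converge locally uniformly on the closed strip. The convergence is smooth away from the crests, and everywhere if $\kappa>0$. The functions $\psi$ converge in the same way, because $\psi+\frac\ga2\eta^2$ is harmonic with boundary values $\frac\ga2\eta_0^2$ and $-m$. The limit satisfies the boundary conditions and has crest speed $\kappa$.

If $\Lambda\to\infty$, Proposition~\ref{prop:long} shows that the limit has $\eta_0\to1$ and $\theta\to0$ as $x\to\infty$. So it approaches a shear flow of depth $1$, whose surface speed is $q_t\ge q_*(\ga)>\kappa$. If $\Lambda$ is fixed, then $\kappa=0$ and $q_t\ge q_*(\ga)-\frac14$. In both cases the limit is not flat.

As in Step 3, the Hopf lemma gives $\eta_0'<0$ between crest and trough, and \eqref{breadth} gives $\xi_0>0$ there. In the periodic case \eqref{margin} gives $\xi_0<\Lambda$. So the surface is a simple curve. It lies above the bed by Proposition~\ref{prop:reg}(a), and $z$ is univalent by Hurwitz's theorem. We have obtained a monotone solution of \eqref{stream}. This proves Theorem~\ref{thm:speed}.

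\emph{The amplitude.}
Now let $\kappa=0$, so that $\sA=\frac12q_t^2$. The upper bound in \eqref{height} comes from Theorem~\ref{thm:bound}. The lower bound follows from $q_t\ge\frac34q_*$ and $q_*^2=\ga q_*+1\ge\ga^2+1$.

\emph{The corner.}
The limit inherits from Proposition~\ref{prop:reg}(a) the estimate
\begin{equation}\label{growth}
|\nabla\Psi|^2\le C(\emax-Y),
\end{equation}
and $\Psi>0$ in $\Omega$. We use the following case of the main theorem of Varvaruca and Weiss \cite{VW}. Suppose that near a stagnation point the surface is a continuous injective curve, that the solution is smooth apart from that point, that $\Psi>0$ in the fluid, and that \eqref{growth} holds. Then at that point the surface has a symmetric corner of $120^\circ$, or ends in a horizontal cusp, or is horizontally flat.

At a horizontal cusp both arcs of the surface leave in the same direction, which is impossible for a symmetric wave. The flat case is excluded as in \cite{V}. In that case the fluid would contain, near the crest, a sector of opening $3\pi/4$ about the downward vertical. Use polar coordinates $(r,\alpha)$ at the crest, with $\alpha=0$ on that vertical. Since $\Psi$ is positive and superharmonic, the maximum principle would give $\Psi\ge c\,r^{4/3}\cos(4\alpha/3)$ in the sector. But \eqref{growth} gives $\Psi\le Cr^{3/2}$ on the vertical. Therefore the crest is a corner of $120^\circ$, and Theorem~\ref{thm:extreme} holds with $L_0=2\Lambda_0d$. \qed

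\end{document}
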